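\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\braket}[1]{\langle #1 \rangle}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Rat}{\mathbb Q}
\newcommand{\field}{\mathbb{F}}
\newcommand{\AR}{\widetilde{R}}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}

\begin{document}
\title{The Asymptotic Rank Conjecture Holds\\ for Sufficiently Rectangular Tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When $k$ is small enough, multiplying an $n\times n^k$ matrix by an $n^k\times n$ matrix costs essentially no more than writing down the $n^2$ entries of the result. We show that, for tensor powers, this phenomenon depends only on the dimensions of the problem. For $k\le 1/119$ and over any field, \emph{every} bilinear map with two inputs of size $n^{1+k}$ and $n^2$ linearly independent outputs has asymptotic rank exactly $n^2$, although a general such map has border rank $\Omega(n^{2+2k})$. More generally, every tensor of format $n^a\times n^b\times n^c$ with $c\ge a+b-\frac{ab}{30(a+b)}$ has asymptotic rank at most $n^c$. To our knowledge this is the first open set of exponents $(a,b,c)$ with $c<a+b$ on which the general form of Strassen's asymptotic rank conjecture is proved.

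The same method shows that every $n\times n\times n$ tensor has asymptotic rank at most $n^{0.6591\omega}\le n^{1.483}$, where $\omega$ is the exponent of matrix multiplication. This improves the exponent $2\omega/3$ obtained by Strassen in 1988, which currently gives $n^{3/2}$.
\end{abstract}

\section{Introduction}

\paragraph{Background.}
Let $\omega(x,y,z)$ be the exponent of the product of an $n^x\times n^y$ matrix by an $n^y\times n^z$ matrix. Write $\omega=\omega(1,1,1)$ and $\alpha=\sup\{k\:|\:\omega(1,k,1)=2\}$. Coppersmith \cite{Cop82} discovered in 1982 that $\alpha$ is positive, so that the exponent of matrix multiplication is known exactly for a whole range of shapes. His bound $\alpha>0.172$ was raised to $0.29462$ by Coppersmith himself \cite{Cop97}, to $0.30298$ by Le Gall \cite{LeG12} and, after further refinements of the laser method, to $0.321334$ \cite{VXXZ24}. Very recently OpenAI \cite{Ope26a} proved $\omega\le 9/4$ by a different method, from which Uzna\'nski \cite{Uzn26} derived $\alpha\ge 1/2$. Both bounds hold over every field \cite{ABZ26}.

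It is natural to ask how much of this is due to the structure of matrix multiplication. A bilinear map is described by a tensor $t$, and the cost of its tensor powers is measured by the \emph{asymptotic rank}
$$
\AR(t)=\lim_{N\to\infty}R(t^{\otimes N})^{1/N},
$$
where $R$ denotes the rank. For instance, the product of two $n\times n$ matrices has asymptotic rank $n^\omega$. Strassen's asymptotic rank conjecture \cite{Str94}, in the general form of \cite[Problem 15.5]{BCS97}, predicts that no structure is needed at all: every tensor of format $A\times B\times C$ should satisfy $\AR(t)\le\max(A,B,C)$. The conjecture implies $\omega=2$, and it has received much attention because of its consequences for exponential-time algorithms \cite{BK24,Pra24}.

Two numbers measure the progress on this conjecture, in the same way as $\omega$ and $\alpha$ do for matrix multiplication. The first is the worst-case exponent $\sigma$, the smallest number such that every $n\times n\times n$ tensor has asymptotic rank at most $n^\sigma$ (see \cite{KM25}). The second is the \emph{worst-case dual exponent}
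$$
\alpha^\ast=\sup\big\{k\:\big|\:\AR(t)\le n^2\textrm{ for all $n$ and all $t$ of format }\floor{n^{1+k}}\times\floor{n^{1+k}}\times n^2\big\}.
$$
This is the format of the product of an $n\times n^k$ matrix by an $n^k\times n$ matrix, so $\alpha^\ast\le\alpha$. The conjecture predicts $\sigma=\alpha^\ast=1$.

Strassen \cite{Str88} showed that $\sigma\le 2\omega/3$ (see also \cite{Bra+26}), which now gives $\sigma\le 3/2$. Speedup theorems \cite{AL26} improve bounds on the asymptotic rank of tensors of fixed format but, to our knowledge, do not lower this exponent. Less is known about $\alpha^\ast$. The conjectured bound is trivial when $C\ge AB$. It is classical when $C>(A-1)(B-1)$, because over an algebraically closed field a general space of $A\times B$ matrices of such a dimension is spanned by matrices of rank one. In the logarithmic scale these formats collapse to the trivial ones, and we are not aware of any lower bound better than $\alpha^\ast\ge 0$.

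\paragraph{Short description of the approach by Strassen.}
The coefficients of a tensor can be absorbed into any one of its three groups of variables. This embeds a tensor of format $A\times B\times C$ in a matrix-vector product, in a vector-matrix product, and in an outer product. Using each of the three embeddings on one third of the factors of $t^{\otimes N}$ gives the bound $\sigma\le 2\omega/3$.

This approach cannot show that $\alpha^\ast>0$, even if $\omega=2$. Indeed, suppose that $A=B$ and $C<A^2$. The outer product has $A^2$ outputs, so it cannot be used on a positive fraction of the factors. If only the other two embeddings are used, the sizes of the two input matrices multiply to $(A^2C)^N$, and one of them is exponentially larger than $C^N$.

\paragraph{Statement of our results and discussion.}
We give a new reduction from arbitrary tensors to rectangular matrix multiplication. It preserves the number of outputs, and it produces a matrix product with a small inner dimension. All our results hold over every field. The main one is the following.

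\begin{theorem}\label{th_rect}
Let $n>1$, and let $a,b,c$ be positive real numbers such that
$$
c\ge a+b-\frac{1}{30}\cdot\frac{ab}{a+b}.
$$
Then every tensor $t$ of format $A\times B\times C$ with $A\le n^a$, $B\le n^b$ and $C\le n^c$ satisfies $\AR(t)\le n^c$. In particular $\alpha^\ast\ge 1/119$.
\end{theorem}

The bound is optimal. If $C=n^c$ and the $C$ outputs of $t$ are linearly independent, then $\AR(t)\ge C$, so Theorem \ref{th_rect} determines the asymptotic rank exactly. Tensor powers are essential here: by counting dimensions, a general tensor over an algebraically closed field has border rank at least $ABC/(A+B+C)$. For example, a general tensor of format $100\times100\times 9300$ has border rank at least $9790$, and its asymptotic rank is $9300$.

The same ideas apply to square formats.

\begin{theorem}\label{th_square}
Every tensor $t$ of format $n\times n\times n$ satisfies $\AR(t)\le n^{0.6591\omega}$. In particular $\sigma<1.483$.
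\end{theorem}

Our reductions use matrix multiplication as a black box, and the qualitative conclusions do not depend on the recent bounds of \cite{ABZ26,Ope26a,Uzn26}. The inequality $\sigma<2\omega/3$ holds whatever the value of $\omega$ is, and $\alpha^\ast>0$ already follows from Coppersmith's theorem that $\alpha>0$. Table \ref{table_results} summarizes the numerical results.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
bound used for matrix multiplication & Strassen's reduction & this paper\\
\hline
$\alpha>0.30298$ \cite{LeG12} & $\alpha^\ast\ge 0$ & $\alpha^\ast\ge 1/479$\\
$\alpha\ge 1/2$ \cite{ABZ26,Uzn26} & $\alpha^\ast\ge 0$ & $\alpha^\ast\ge 1/119$\\
$\omega\le 9/4$ \cite{ABZ26,Ope26a} & $\sigma\le 1.5$ & $\sigma<1.483$\\
$\omega=2$ (conjectured) & $\sigma\le 4/3$ & $\sigma\le 1.3182$\\
\hline
\end{tabular}
\caption{Bounds for arbitrary tensors obtained from bounds for matrix multiplication.\label{table_results}}
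\end{table}

We do not improve the bounds on $\omega$ or $\alpha$ themselves. The formats covered by Theorem \ref{th_rect} are also far from the square ones, which we do not settle.

\subsection{Applications}

\paragraph{Evaluating tensor powers.}
Suppose that $t^{\otimes m}$ has rank at most $r$ and that its three dimensions are at most $r$. Applying this decomposition recursively, as in Yates's algorithm \cite{Yat37}, evaluates the bilinear map $t^{\otimes mN}$ with $O(Nr^N)$ arithmetic operations. Hence, for any fixed tensor $t$ as in Theorem \ref{th_rect} with $C=n^c$, and for any $\epsilon>0$, the map $t^{\otimes N}$ can be evaluated with $O(C^{(1+\epsilon)N})$ operations. This is almost linear in the size of its output.

\paragraph{Generalized convolutions.}
Write $[A]=\{1,\ldots,A\}$ and fix a function $\pi\colon[A]\times[B]\to[C]$. The $\pi$-convolution of two arrays $g\colon[A]^N\to\field$ and $h\colon[B]^N\to\field$ is the array
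$$
(g\ast_\pi h)(w)=\sum_{u,v\::\:\pi(u_i,v_i)=w_i\textrm{ for all }i}g(u)h(v),\qquad w\in[C]^N.
$$
This map is the $N$-th power of a fixed tensor. Brand, Curticapean, Li and Pratt \cite{BCLP26} used Strassen's bound to compute it with $O(A^{(2\omega/3+\epsilon)N})$ operations when $A=B=C$. Theorem~\ref{th_square} lowers this to $O(A^{1.483N})$. For the formats of Theorem \ref{th_rect} we obtain $O(C^{(1+\epsilon)N})$ operations for every function $\pi$.

\subsection{Overview of our techniques and organization of the paper}

\paragraph{Overview of our techniques.}
It helps to picture three players $X$, $Y$ and $Z$, who own the three groups of variables. Embedding a tensor in a matrix product amounts to building it from indices that are each shared by two players. In a thin matrix product, $X$ and $Y$ share very little. We want such an embedding in which the indices seen by $Z$ take no more values than there are outputs.

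Take two copies of a tensor, and give the coefficients of the first to $X$ and those of the second to $Y$. Then $Z$ sees exactly its own indices. The price is that $X$ and $Y$ must exchange two indices, one in each direction. The first ingredient of our proof is that this exchange, viewed as a permutation matrix, is the sum of two matrices of different kinds. The first is a short sum of Kronecker products, so it requires $X$ and $Y$ to share very little. The second has slightly less than full rank.

The tensor splits accordingly into two terms, and the first term is a thin matrix product. The key step is to embed the second term in a \emph{different} way: we give the coefficients of both copies to $Z$. This would normally make $Z$ see too much, but the rank deficiency pays exactly for the excess. What remains is an outer product times one new tensor. The new tensor has the same kind of format as the original, with twice the gap between $C$ and $AB$ in the logarithmic scale. Since two tensors have been traded for one, we can repeat the process until the part that is left is small enough for Strassen's embedding.

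For square formats we use three copies, one for each player, and split the three exchanges between them.

The matrix decomposition is an instance of the interpolation method of Alman and Williams \cite{AW17} for the non-rigidity of Kronecker powers (see also \cite{Alm21}), and we claim no novelty for the method. A decomposition of the same type, with two equal ranks, is given by Hrube\v{s}'s subquadratic sum-of-squares identities \cite{Hru24}. Rewriting two crossing wires of a tensor network as a signed sum, whose terms are evaluated along different cuts, is also the basis of the recently announced subexponential algorithm for 3-SAT \cite{Ope26b}; see also the circuits for hyperclique tensors in \cite{Alm+26}. Those works concern networks and forms with many inputs. Our contribution is to create such a crossing inside a tensor with only three groups of variables, and to derive from it a recursion that loses nothing in the number of outputs.

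\paragraph{Organization of the paper.}
Section \ref{sec_prelim} recalls the known results that we use, and Section~\ref{sec_strassen} presents Strassen's construction. Section \ref{sec_matrix} proves the matrix decomposition. Section \ref{sec_construction} describes our two reductions, and Section \ref{sec_analysis} turns them into upper bounds on the asymptotic rank. The parameters are chosen in Section \ref{sec_optimization}.

\section{Preliminaries}\label{sec_prelim}
Throughout the paper $\field$ is an arbitrary field, and logarithms are in base 2.

\subsection{Tensors and rectangular matrix multiplication}
A tensor of format $A\times B\times C$ is a trilinear form
$$
t=\sum_{i\in[A]}\sum_{j\in[B]}\sum_{k\in[C]}t(i,j,k)\,x_iy_jz_k
$$
with coefficients in $\field$. For real numbers $a,b,c\ge0$, we say that $t$ has \emph{size} $(a,b,c)$ if $A\le 2^a$, $B\le 2^b$ and $C\le 2^c$. A tensor $t'$ is a \emph{restriction} of $t$, written $t'\le t$, if it is obtained from $t$ by a linear substitution in each of the three groups of variables. Adding unused variables gives a tensor equivalent to $t$ for this preorder. We write $\oplus$ for the direct sum and $\otimes$ for the tensor product. If $t$ and $t'$ use the same variables, then $t+t'\le t\oplus t'$.

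The tensor of matrix multiplication is
$$
\braket{m_1,m_2,m_3}=\sum_{u\in[m_1]}\sum_{v\in[m_2]}\sum_{w\in[m_3]}x_{uv}\,y_{vw}\,z_{uw},
$$
and $\omega(x,y,z)$ is the infimum of all $\tau$ such that $R(\braket{\ceil{n^x},\ceil{n^y},\ceil{n^z}})=O(n^\tau)$. This function is symmetric, nondecreasing and homogeneous of degree one. Our best constants use the following two bounds.

\begin{theorem}[\cite{Ope26a,Uzn26}; over every field, \cite{ABZ26}]\label{th_known}
We have $\omega\le 9/4$. Moreover, if $x,z>0$ and $0\le y\le xz/(x+z)$, then $\omega(x,y,z)=x+z$.
\end{theorem}

\subsection{Strassen's spectral theorem}
A \emph{spectral point} is a map $\varphi$ from tensors to nonnegative real numbers such that $\varphi(\braket{1,1,1})=1$ and, for all $t$ and $t'$,
$$
\varphi(t\oplus t')=\varphi(t)+\varphi(t'),\qquad \varphi(t\otimes t')=\varphi(t)\varphi(t'),\qquad t'\le t\ \Longrightarrow\ \varphi(t')\le\varphi(t).
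$$
These properties imply $\varphi(t+t')\le\varphi(t)+\varphi(t')$ and $\varphi(t)\le R(t)$.

\begin{theorem}[\cite{Str88}; see also \cite{WZ}]\label{th_spectral}
For every tensor $t$, the asymptotic rank $\AR(t)$ is the maximum of $\varphi(t)$ over all spectral points $\varphi$.
\end{theorem}

From now on we fix a spectral point $\varphi$. The function $m\mapsto\varphi(\braket{m,1,1})$ is multiplicative and nondecreasing, so it is a power of $m$, and the same holds in the other two positions. There are thus numbers $p_1,p_2,p_3\ge 0$ such that
$$
\varphi(\braket{m_1,m_2,m_3})=m_1^{p_1}m_2^{p_2}m_3^{p_3}.
$$
Since $\varphi$ is bounded by the rank, for all $x,y,z\ge 0$ we have
\begin{equation}\label{eq_omega}
xp_1+yp_2+zp_3\le\omega(x,y,z).
\end{equation}

The quantity we will study is the worst-case exponent of $\varphi$ in a given shape:
$$
\Phi(a,b,c)=\sup\left\{\frac{\log\varphi(t)}{N}\:\Big|\:N>0\textrm{ real, and $t\neq0$ has size }(Na,Nb,Nc)\right\}.
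$$
By definition, $\varphi(t)\le 2^{N\Phi(a,b,c)}$ for every tensor $t$ of size $(Na,Nb,Nc)$.

\section{Strassen's Construction}\label{sec_strassen}
Let $t$ have format $A\times B\times C$. Writing
$$
t=\sum_{k,j}\Big(\sum_it(i,j,k)x_i\Big)y_jz_k
$$
shows that $t\le\braket{C,B,1}$. Absorbing the coefficients into the $y$-variables or the $z$-variables gives, in the same way, $t\le\braket{1,A,C}$ and $t\le\braket{A,1,B}$. We record the consequences for $\varphi$.

\begin{lemma}[\cite{Str88}]\label{lemma_strassen}
For all $a,b,c\ge0$,
$$
\Phi(a,b,c)\le\min\{cp_1+bp_2,\ ap_2+cp_3,\ ap_1+bp_3\}.
$$
Moreover $|p_1-p_3|\le p_2$.
\end{lemma}
\begin{proof}
The first claim follows by applying $\varphi$ to the three restrictions above. The second follows from their special cases $\braket{2,1,1}\le\braket{1,2,2}$ and $\braket{1,1,2}\le\braket{2,2,1}$.
\end{proof}

Averaging the three bounds for $a=b=c=1$ and using (\ref{eq_omega}) gives $\sigma\le 2\omega/3$.

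\section{A Matrix Decomposition Problem}\label{sec_matrix}
This section is independent of the rest of the paper.

\subsection{Problem setting}
Let $L$ be a positive integer. For $i,i',j,j'\in\{0,1\}^L$, let $D(i,i',j,j')$ be $1$ if $i=i'$ and $j=j'$, and $0$ otherwise. We look for decompositions $D=D_1+D_2$ over $\field$ of the form
\begin{equation}\label{eq_dec}
D_1(i,i',j,j')=\sum_{\ell=1}^{M}E_\ell(i',j)\,E'_\ell(j',i),\qquad
D_2(i,i',j,j')=\sum_{\ell=1}^{M'}F_\ell(i',j')\,F'_\ell(i,j).
\end{equation}
Each of the two forms can represent $D$ alone, but only with $4^L$ terms.

\begin{definition}
A pair $(r,r')$ of nonnegative real numbers is \emph{admissible} if, for every large enough $L$, there is a decomposition $D=D_1+D_2$ as in (\ref{eq_dec}) with $M\le 2^{rL}$ and $M'\le 2^{r'L}$. For $0<\Delta\le 2$, let $\rho(\Delta)$ be the infimum of all $r$ such that $(r,2-\Delta)$ is admissible.
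\end{definition}

The function $\rho$ is nondecreasing and bounded by 2. Exchanging $j$ and $j'$ leaves $D$ unchanged and exchanges the two forms in (\ref{eq_dec}), which gives the following fact.

\begin{fact}\label{fact_sym}
If $(r,r')$ is admissible, then so is $(r',r)$.
\end{fact}

\subsection{Statement of the result}
For $0\le\xi\le 1$ define
$$
f(\xi)=-\xi\log\xi-(1-\xi)\log(1-\xi)+\xi\log 3 .
$$
This function increases on $[0,3/4]$, and its maximum is $f(3/4)=2$.

\begin{proposition}\label{prop_swap}
Let $0\le \xi_0<1/4<\xi_1\le 3/4$. Every pair $(r,r')$ such that
$$
r\ge f(\xi_1-\xi_0)\qquad\textrm{and}\qquad r'>\max\{f(1-\xi_0),f(1-\xi_1)\}
$$
is admissible. In particular, $\rho(\Delta)\le f(\sqrt{2\Delta})$ for $0<\Delta\le 1/8$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop_swap}}
View $D$ as a matrix $S$ with rows indexed by $(i',j')$ and columns indexed by $(j,i)$. This matrix exchanges the two factors of $\field^{2^L}\otimes\field^{2^L}$. A decomposition (\ref{eq_dec}) is the same as an equality $S=K+K'$, where $K$ is a sum of $M$ Kronecker products of $2^L\times 2^L$ matrices and $K'$ has rank at most $M'$. We will construct $K$ and $K'$ with integer entries.

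For $\nu\in[L]$, let $S_\nu$ be the permutation matrix that exchanges the $\nu$-th bits of the two strings. These matrices commute, and $S=S_1\cdots S_L$. Over $\Rat$, the exchange of two bits has the eigenvalue $1$ with multiplicity three and the eigenvalue $-1$ with multiplicity one. Therefore
$$
\Rat^{2^L}\otimes\Rat^{2^L}=\bigoplus_{w=0}^LV_w,\qquad \dim V_w=\binom{L}{w}3^{L-w},
$$
where $V_w$ is the sum of the joint eigenspaces on which exactly $w$ of the $S_\nu$ act as $-1$. On $V_w$ the matrix $S$ acts as $(-1)^w$, and the integer matrix
$$
e_h=\sum_{U\subseteq[L],\ |U|=h}\ \prod_{\nu\in U}(I-S_\nu)
$$
acts as $2^h\binom{w}{h}$.

Let $w_0=\ceil{\xi_0L}$, $w_1=\floor{\xi_1L}$ and $g=w_1-w_0$, with $L$ large enough that $g\ge0$. Consider the polynomial
$$
P(w)=(-1)^{w_0}\sum_{m=0}^{g}(-2)^m\binom{w-w_0}{m}.
$$
By the binomial theorem, $P(w)=(-1)^w$ for all integers $w$ with $w_0\le w\le w_1$. By Vandermonde's identity,
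$$
P(w)=\sum_{h=0}^gc_h\,2^h\binom{w}{h},\qquad\textrm{where}\quad c_h=(-1)^{w_0}\sum_{m=h}^g(-1)^m2^{m-h}\binom{-w_0}{m-h}\in\Int .
$$
Set $K=\sum_{h=0}^gc_he_h$ and $K'=S-K$. To estimate $M$ and $M'$ we use the Chernoff bounds
$$
\sum_{h\le\xi L}\binom{L}{h}3^h\le 2^{f(\xi)L}\ \textrm{ for }\xi\le \tfrac34,
\qquad
\sum_{h\ge\xi L}\binom{L}{h}3^h\le 2^{f(\xi)L}\ \textrm{ for }\xi\ge \tfrac34.
$$

Complete the identity matrix to a basis of the $2\times 2$ matrices over $\field$. Let $\mathcal{W}$ be the span of the Kronecker products of $L$ basis elements in which at most $g$ factors differ from the identity. Each product $\prod_{\nu\in U}(I-S_\nu)$ acts only on the bits in $U$. Hence $K\in\mathcal{W}\otimes\mathcal{W}$, and $K$ is a sum of at most
$$
\dim\mathcal{W}=\sum_{h\le g}\binom{L}{h}3^h\le 2^{f(\xi_1-\xi_0)L}
$$
Kronecker products.

The matrix $K'$ acts on $V_w$ as $(-1)^w-P(w)$, which vanishes unless $w<\xi_0L$ or $w>\xi_1L$. Its rank over $\Rat$ is thus at most $2^{f(1-\xi_0)L}+2^{f(1-\xi_1)L}$, which is less than $2^{r'L}$ for large $L$. The rank of an integer matrix over $\field$ is at most its rank over $\Rat$. This proves the first claim.

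For the second claim take $\xi_0=1/4-\epsilon$ and $\xi_1=1/4+\epsilon$, with $\epsilon=\sqrt{\Delta/2}$. We have $f'(3/4)=0$ and $f''(\xi)=-1/(\xi(1-\xi)\ln 2)<-4$, so $f(3/4\pm\epsilon)<2-2\epsilon^2=2-\Delta$.\qed

\section{Reductions to Rectangular Matrix Multiplication}\label{sec_construction}
We now use admissible pairs to prove two inequalities for the function $\Phi$.

\subsection{The construction with two copies}
For $a,b>0$ we write $\mu=ab/(a+b)$, so that $1/\mu=1/a+1/b$.

\begin{proposition}\label{prop_two}
Let $(r,r')$ be admissible and let $a,b,c>0$. Then
$$
\frac{\Phi(a,b,c)}{\mu}\le\max\left\{\frac{c}{b}\,p_1+r\,p_2+\frac{c}{a}\,p_3,\ \ \frac{a}{b}\,p_1+\frac{b}{a}\,p_3+\Phi(1,1,r')\right\}.
$$
\end{proposition}
\begin{proof}
Let $\Gamma$ denote the right-hand side. Multiplying $a,b,c$ by a common factor leaves $\Gamma$ unchanged and multiplies $\mu$ by this factor. It is thus enough to show that $\log\varphi(t)\le\mu\Gamma$ for every nonzero tensor $t$ of size $(a,b,c)$.

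Let $L$ be large, and put $t_1=t^{\otimes\floor{L/b}}$ and $t_2=t^{\otimes\floor{L/a}}$. After adding unused variables, $t_1$ has format $A_1\times 2^L\times C_1$ and $t_2$ has format $2^L\times B_2\times C_2$, where
$$
A_1\le 2^{aL/b},\qquad C_1\le 2^{cL/b},\qquad B_2\le 2^{bL/a},\qquad C_2\le 2^{cL/a}.
$$
Summing over all the indices that appear, we have
$$
t_1\otimes t_2=\sum t_1(i_1,j,k_1)\,t_2(i,j_2,k_2)\,D(i,i',j,j')\ x_{i_1i'}\,y_{j'j_2}\,z_{k_1k_2}.
$$
Substituting $D=D_1+D_2$ gives $t_1\otimes t_2=T_1+T_2$. We group the factors differently in the two terms.

In the first term, the coefficients of $t_1$ go with the $x$-variables and those of $t_2$ go with the $y$-variables. Define the linear forms
$$
X_{k_1\ell}=\sum_{i_1,i',j}t_1(i_1,j,k_1)E_\ell(i',j)\,x_{i_1i'},\qquad
Y_{\ell k_2}=\sum_{j',j_2,i}t_2(i,j_2,k_2)E'_\ell(j',i)\,y_{j'j_2}.
$$
Then $T_1=\sum_{k_1,\ell,k_2}X_{k_1\ell}\,Y_{\ell k_2}\,z_{k_1k_2}$, so that
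\begin{equation}\label{eq_T1}
T_1\le\braket{C_1,M,C_2}.
\end{equation}

In the second term, the coefficients of both tensors go with the $z$-variables. Define
$$
Z_{i_1j_2\ell}=\sum_{i,j,k_1,k_2}t_1(i_1,j,k_1)\,t_2(i,j_2,k_2)\,F'_\ell(i,j)\,z_{k_1k_2}.
$$
Then $T_2=\sum_{i_1,j_2}\sum_{i',j',\ell}F_\ell(i',j')\,x_{i_1i'}\,y_{j'j_2}\,Z_{i_1j_2\ell}$, so that
\begin{equation}\label{eq_T2}
T_2\le\braket{A_1,1,B_2}\otimes t_F,\qquad\textrm{where}\quad t_F=\sum_{i',j',\ell}F_\ell(i',j')\,x_{i'}y_{j'}z_\ell .
\end{equation}

The tensor $t_F$ has size $(L,L,r'L)$, and thus $\varphi(t_F)\le 2^{L\Phi(1,1,r')}$. By (\ref{eq_T1}) and (\ref{eq_T2}), both $\varphi(T_1)$ and $\varphi(T_2)$ are at most $2^{L\Gamma}$. Therefore
$$
(\floor{L/b}+\floor{L/a})\log\varphi(t)\le 1+L\Gamma .
$$
Dividing by $L$ and letting $L$ tend to infinity gives $\log\varphi(t)\le\mu\Gamma$.
\end{proof}

\subsection{The construction with three copies}
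Write $s=p_1+p_2+p_3$, and let $p_{\min}$ and $p_{\max}$ be the smallest and the largest of the $p_i$.

\begin{proposition}\label{prop_three}
Let $(r,r')$ be admissible. Then
$$
3\,\Phi(1,1,1)\le\max\{rs,\ 2s-p_{\min}+r'p_{\max}\}.
$$
\end{proposition}
\begin{proof}
Let $\Gamma$ denote the right-hand side. We show that $\varphi(t)^3\le 4\cdot 2^{L\Gamma}$ for every large enough $L$ and every tensor $t$ of format $2^L\times2^L\times2^L$. This suffices: if $t_0\neq0$ has size $(N,N,N)$, we apply the bound to $t=t_0^{\otimes\floor{L/N}}$ and let $L$ tend to infinity, which gives $3\log\varphi(t_0)\le N\Gamma$.

For three arrays $G,G',G''$, each with four indices in $\{0,1\}^L$, define
\begin{align*}
T[G,G',G'']=\sum\ &t(i_1,j_1,k_1)\,t(i_2,j_2,k_2)\,t(i_3,j_3,k_3)\\
&\times G(i_2,i_2',j_1,j_1')\,G'(j_3,j_3',k_2,k_2')\,G''(k_1,k_1',i_3,i_3')\\
&\times x_{i_1i_2'i_3'}\,y_{j_1'j_2j_3'}\,z_{k_1'k_2'k_3},
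\end{align*}
where the sum is over all the indices. Then $t^{\otimes 3}=T[D,D,D]$, and by multilinearity
\begin{equation}\label{eq_four}
t^{\otimes 3}=T[D_1,D_1,D_1]+T[D_2,D,D]+T[D_1,D_2,D]+T[D_1,D_1,D_2].
\end{equation}

The first term is equal to $\sum_{\ell_1,\ell_2,\ell_3}X_{\ell_3\ell_1}Y_{\ell_1\ell_2}Z_{\ell_3\ell_2}$, where
\begin{align*}
X_{\ell_3\ell_1}&=\sum t(i_1,j_1,k_1)\,E_{\ell_1}(i_2',j_1)\,E'_{\ell_3}(i_3',k_1)\,x_{i_1i_2'i_3'},\\
Y_{\ell_1\ell_2}&=\sum t(i_2,j_2,k_2)\,E_{\ell_2}(j_3',k_2)\,E'_{\ell_1}(j_1',i_2)\,y_{j_1'j_2j_3'},\\
Z_{\ell_3\ell_2}&=\sum t(i_3,j_3,k_3)\,E_{\ell_3}(k_1',i_3)\,E'_{\ell_2}(k_2',j_3)\,z_{k_1'k_2'k_3},
\end{align*}
and each sum is over the indices that do not appear on its left-hand side. This term is therefore a restriction of $\braket{M,M,M}$, and its value under $\varphi$ is at most $2^{Lrs}$.

Next consider a term $T[G,D_2,G'']$, with $G$ and $G''$ arbitrary. Apart from the variables, the only factor that involves $j_3'$ or $k_2'$ is $F_\ell(j_3',k_2')$. We absorb all the other coefficients into the $x$-variables, and obtain linear forms $X'$ in these variables such that
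$$
T[G,D_2,G'']=\sum_{k_1',k_3}\ \sum_{j_1',j_2,\ell}\ \sum_{k_2'}X'_{(k_1',k_3),(j_1',j_2,\ell)}\Big(\sum_{j_3'}F_\ell(j_3',k_2')\,y_{j_1'j_2j_3'}\Big)z_{k_1'k_2'k_3}.
$$
This is a restriction of $\braket{4^L,4^LM',2^L}$. The definition of $T[G,G',G'']$ keeps its form under a cyclic permutation of the three groups of variables and of the three copies. Each of the last three terms in (\ref{eq_four}) is thus a restriction of a matrix product with dimensions $4^L$, $4^LM'$ and $2^L$, in some order. Its value under $\varphi$ is at most $2^{L(2s-p_{\min}+r'p_{\max})}$. Adding the four bounds completes the proof.
\end{proof}

\section{Upper Bounds on the Asymptotic Rank}\label{sec_analysis}

\subsection{The recursion}
Proposition \ref{prop_two} leaves us with the quantity $\Phi(1,1,r')$, which we bound by applying the same proposition repeatedly. For an integer $j\ge0$ and $0<\Delta\le 2^{-j}$, define
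$$
\beta_j(\Delta)=\max\left\{\frac{1}{2^j},\ \frac{\rho(2\Delta)}{2},\ \frac{\rho(4\Delta)}{4},\ \ldots,\ \frac{\rho(2^j\Delta)}{2^j}\right\}.
$$
Thus $\beta_0(\Delta)=1$, and $\beta_j(\Delta)=\frac12\max\{\rho(2\Delta),\beta_{j-1}(2\Delta)\}$ for $j\ge 1$.

\begin{lemma}\label{lemma_rec}
For $j\ge0$ and $0<\Delta\le 2^{-j}$,
$$
\Phi(1,1,2-\Delta)\le\Big(1-\frac{\Delta}{2}\Big)(p_1+p_3)+\beta_j(\Delta)\,p_2 .
$$
\end{lemma}
\begin{proof}
For $j=0$ this is the average of the first two bounds of Lemma \ref{lemma_strassen}. Let $j\ge 1$. Apply Proposition \ref{prop_two} with $a=b=1$, $c=2-\Delta$ and $r'=2-2\Delta$, and let $r$ tend to $\rho(2\Delta)$. Since $\mu=1/2$, we get
$$
2\,\Phi(1,1,2-\Delta)\le\max\big\{(2-\Delta)(p_1+p_3)+\rho(2\Delta)p_2,\ \ p_1+p_3+\Phi(1,1,2-2\Delta)\big\}.
$$
By the induction hypothesis, the second entry is at most $(2-\Delta)(p_1+p_3)+\beta_{j-1}(2\Delta)p_2$. Dividing by two gives the claim.
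\end{proof}

\subsection{Main theorem}
The following theorem bounds the asymptotic rank of an arbitrary tensor by the cost of a matrix product with the same number of outputs.

\begin{theorem}\label{maintheorem}
Let $a,b,c>0$, and put $\mu=ab/(a+b)$ and $\Delta=(a+b-c)/\mu$. Suppose that $0<\Delta\le 2^{-j}$ for an integer $j\ge 0$, and let
$$
\gamma=\max\left\{\rho(\Delta),\ \beta_j(\Delta)+\frac{\Delta}{2}\right\}.
$$
Then every nonzero tensor $t$ of size $(a,b,c)$ satisfies
$$
\log\AR(t)\le\omega\left(\frac{ac}{a+b},\ \gamma\mu,\ \frac{bc}{a+b}\right).
$$
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop_two} with $r'=2-\Delta$, and let $r$ tend to $\rho(\Delta)$. The first entry of the maximum is then at most $\frac cbp_1+\gamma p_2+\frac cap_3$. We show that the same bound holds for the second entry.

Write $d=a+b-c$ and $\eta=d/b-\Delta/2$. Since $d/a+d/b=\Delta$, we have $|\eta|\le\Delta/2$ and
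$$
\frac ab+1-\frac\Delta2=\frac cb+\eta,\qquad\qquad \frac ba+1-\frac\Delta2=\frac ca-\eta .
$$
By Lemma \ref{lemma_rec}, the second entry is therefore at most
$$
\frac cb\,p_1+\frac ca\,p_3+\beta_j(\Delta)\,p_2+\eta(p_1-p_3),
$$
and Lemma \ref{lemma_strassen} gives $\eta(p_1-p_3)\le\Delta p_2/2$. Multiplying by $\mu$, we obtain
$$
\log\varphi(t)\le\Phi(a,b,c)\le\frac{ac}{a+b}\,p_1+\gamma\mu\,p_2+\frac{bc}{a+b}\,p_3 .
$$
This holds for every spectral point $\varphi$, so the theorem follows from (\ref{eq_omega}) and Theorem \ref{th_spectral}.
\end{proof}

The inner dimension vanishes with $\Delta$. Indeed, Proposition \ref{prop_swap} gives $\rho(\Delta)=O(\sqrt\Delta\log(1/\Delta))$. Choosing $j$ such that $2^{-j}\le\sqrt\Delta<2^{1-j}$, we get
\begin{equation}\label{eq_gamma}
\gamma=O\big(\sqrt{\Delta}\,\log(1/\Delta)\big)\qquad\textrm{as }\Delta\to0.
\end{equation}

\section{Optimization}\label{sec_optimization}
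We use the three choices of parameters in Table \ref{table_values}. By Proposition \ref{prop_swap}, the pairs in its last row are admissible.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$\xi_0$ & $0.176$ & $0.161$ & $0.204$\\
$\xi_1$ & $0.330$ & $0.347$ & $0.298$\\
\hline
$f(\xi_1-\xi_0)$ & $0.8638\ldots$ & $0.9878\ldots$ & $0.5986\ldots$\\
$2-f(1-\xi_0)$ & $0.02274\ldots$ & $0.0335\ldots$ & $0.0085\ldots$\\
$2-f(1-\xi_1)$ & $0.0231\ldots$ & $0.0336\ldots$ & $0.0085\ldots$\\
\hline
admissible pair & $(0.865,\ 2-0.0227)$ & $(0.988,\ 2-1/30)$ & $(0.6,\ 2-1/120)$\\
\hline
\end{tabular}
\caption{Three admissible pairs. The values of $\xi_0$ and $\xi_1$ are exact.\label{table_values}}
\end{table}

\subsection{Square tensors}
\begin{proof}[Proof of Theorem \ref{th_square}]
Let $\Delta=0.0227$ and $p=s/3$. We claim that $\Phi(1,1,1)\le(2-\Delta)p$.

If $p_{\max}\ge(1+\Delta)p$, then Lemma \ref{lemma_strassen} gives $\Phi(1,1,1)\le s-p_{\max}\le(2-\Delta)p$.

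Otherwise $p_{\min}\ge s-2p_{\max}\ge(1-2\Delta)p$. By Table \ref{table_values} and Fact \ref{fact_sym}, the pair $(r,r')=(2-\Delta,\,0.865)$ is admissible. We have $rs=(6-3\Delta)p=5.9319p$ and
$$
2s-p_{\min}+r'p_{\max}\le\big(5+2\Delta+0.865(1+\Delta)\big)p\le 5.9301p .
$$
The claim follows from Proposition \ref{prop_three}.

By (\ref{eq_omega}) we have $p\le\omega/3$, and $(2-\Delta)/3=0.6591$. Thus $\varphi(t)\le n^{0.6591\omega}$ for every spectral point $\varphi$ and every tensor $t$ of format $n\times n\times n$. Theorem \ref{th_spectral} gives the same bound for $\AR(t)$. Finally, $0.6591\cdot 9/4<1.483$.
\end{proof}

\subsection{Rectangular tensors}
\begin{proof}[Proof of Theorem \ref{th_rect}]
The hypothesis is homogeneous in $(a,b,c)$, so we can take $n=2$. If $c\ge a+b$, then $R(t)\le AB\le 2^c$. Otherwise the parameter $\Delta$ of Theorem \ref{maintheorem} satisfies $0<\Delta\le1/30$, and we apply this theorem with $j=1$.

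Table \ref{table_values} gives $\rho(\Delta)\le 0.988$, and Proposition \ref{prop_swap} gives $\rho(2\Delta)\le f(\sqrt{2/15})<1.53$. Hence $\beta_1(\Delta)+\Delta/2<0.79$, and $\gamma\le0.988$.

Put $x=ac/(a+b)$ and $z=bc/(a+b)$. Since $\mu\le(a+b)/4$, we have
$$
\frac{xz}{x+z}=\mu\cdot\frac{c}{a+b}=\mu\Big(1-\frac{\Delta\mu}{a+b}\Big)\ge\frac{119}{120}\,\mu>\gamma\mu .
$$
Theorem \ref{th_known} then gives $\omega(x,\gamma\mu,z)=x+z=c$, and thus $\AR(t)\le 2^c$.

For $a=b=1+k$ and $c=2$, the hypothesis reads $2k\le(1+k)/60$, that is, $k\le 1/119$. This proves $\alpha^\ast\ge1/119$.
\end{proof}

\subsection{The value {\boldmath$\alpha^\ast$} from earlier bounds}
For $a=b=1+k$ and $c=2$ we have $\mu=(1+k)/2$ and $\Delta=4k/(1+k)$. Theorem \ref{maintheorem} therefore shows that
$$
\alpha^\ast\ge k\qquad\textrm{whenever}\qquad \gamma\cdot\frac{1+k}{2}<\alpha .
$$
By (\ref{eq_gamma}), the product $\gamma(1+k)/2$ tends to zero with $k$. Any positive lower bound on $\alpha$, such as Coppersmith's \cite{Cop82}, thus gives $\alpha^\ast>0$.

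For an explicit value take $k=1/479$, so that $\Delta=1/120$, and take $j=1$. Table \ref{table_values} gives $\rho(\Delta)\le 0.6$ and $\rho(2\Delta)\le 0.988$. Hence $\beta_1(\Delta)=1/2$ and $\gamma\le0.6$. It follows that $\gamma(1+k)/2<0.301$, and Le Gall's bound $\alpha>0.30298$ \cite{LeG12} yields $\alpha^\ast\ge1/479$.

\end{document}
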